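# Codescent for metric spaces: the maximal coarse assembly map is not injective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a metric space $X$ of bounded geometry. The maximal coarse Novikov conjecture predicts that the coarse $K$-homology of $X$ injects into the $K$-theory of its maximal Roe algebra. We disprove this conjecture, even rationally, with an explicit sequence of finite graphs of bounded degree. In particular, no choice of $C^*$-completion makes coarse assembly injective. The same graphs yield closed spin 4-manifolds of bounded geometry whose filling radii tend to infinity while their $K$-areas stay bounded.

## 1. Introduction

Balmer and Matthey [1, 2] read the Baum–Connes Conjecture as a *codescent* statement: the $K$-theory of the $C^*$-algebra of a group should be determined by the finite subgroups, the comparison morphism being the assembly map. For the reduced $C^*$-algebra, this map is now known to be neither injective nor surjective in general [16, 17]. What remains is injectivity for the *maximal* completion. This is the weakest injectivity statement, and it suffices for the applications to higher signatures and to scalar curvature. The most general proofs of injectivity, like those of [20, 24], rest on the large-scale geometry of the group. So one would like to know whether injectivity is a general fact about metric spaces.

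Let us state the question. Let $X$ be a discrete metric space of bounded geometry, for instance the disjoint union of a sequence of finite graphs of bounded degree, placed further and further apart. Its *Rips complex* $P_d(X)$ has as simplices the subsets of diameter at most $d$. Taking indices of elliptic operators defines the *maximal coarse assembly map* of Gong, Wang and Yu [9],
$$\mu_{\max}\colon KX_*(X):=\operatorname*{colim}_d K_*(P_d(X))\longrightarrow K_*(C^*_{\max}(X))$$
(see Appendix A). The *maximal coarse Novikov conjecture* says that $\mu_{\max}$ is injective. In words, a cycle which does not bound at any fixed scale should have a non-zero index.

**Theorem 1.1.** *For every $r\ge3$, there is a sequence of finite connected graphs $X_j$ of uniformly bounded degree, with coarse disjoint union $X$, and a class $y\in KX_r(X)$ of infinite order such that $\mu_{\max}(y)=0$.*

Every $C^*$-completion of the algebraic Roe algebra is a quotient of the maximal one, so the index of $y$ vanishes in all of them. By [20], the theorem can also be read as a failure of the injectivity half of the Baum–Connes Conjecture with coefficients for a principal étale groupoid, with the maximal crossed product.

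Without bounded geometry, counterexamples to coarse injectivity are due to Yu [23] and to Dranishnikov, Ferry and Weinberger [8]. With bounded geometry, we know of no earlier counterexample to the injectivity of $\mu_{\max}$. Expanders obstruct the surjectivity of the reduced map [13, 21], but $\mu_{\max}$ is bijective for expanders of large girth [22] and, more generally, for spaces with a fibred coarse embedding into Hilbert space [5]. Property (T) is known to obstruct the *surjectivity* of $\mu_{\max}$ [22]. The kernel class constructed for groups in [16] survives in the maximal algebra, by a theorem of Hanke and Schick [12].

The idea of the proof is simple. Each $X_j$ has two ends, both large $r$-dimensional tori, and $y$ is the difference of their fundamental classes. Between the ends lies a stack of Schreier graphs of a group $\Gamma$ which maps onto $\mathbb Z^r$ with Kazhdan kernel. The extension is twisted so that the fundamental class of $\mathbb Z^r$ does *not* lift to $\Gamma$. This keeps the two tori from being homologous. On the other hand, property (T) makes $C^*(\mathbb Z^r)$ a direct summand of the maximal algebra of $\Gamma$, so the index of the torus *does* lift. An expanding endomorphism of $\Gamma$ then slides this index from one end to the other.

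Several ingredients are borrowed. The use of Kazhdan projections on sequences of finite quotients comes from Higson, Lafforgue and Skandalis [13]. The idea of pushing a Bott class along a tower of expanders comes from [16], where it is carried out in the reduced norm. Our Sliding Lemma is the basic relation in the Toeplitz algebra of a self-similar group, as in Pimsner [19] and Nekrashevych [15]. Our Schreier graphs are relatives of the expanders of Margulis [14].

We stress that we do *not* settle the injectivity of the maximal assembly map for *groups*. Corollary 6.2 says what our example gives in that direction.

The paper is organized as follows.

In Section 2, we attach graphs $X_j$ and a class $y$ to a group with a suitable endomorphism.

Section 3 is the analytic half of the proof. We show that $\mu_{\max}(y)=0$ as soon as the relevant kernel has property (T).

In Section 4, we write down our group. Section 5 is the topological half of the proof: for that group, $y$ has infinite order.

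Section 6 draws two consequences, one for Gromov's $K$-area and one for coarse embeddings into groups.

Appendix A recalls what we need about maximal Roe algebras.

## 2. Towers of Schreier graphs

We introduce the graphs in the generality in which the analytic argument works. Group $C^*$-algebras are always the maximal ones.

**Definition 2.1.** An *expanding triple* $(\Gamma,\varphi,x)$ of rank $r$ consists of a finitely generated group $\Gamma$, an injective endomorphism $\varphi$ of $\Gamma$ with image of finite index, and a surjective homomorphism $x\colon\Gamma\to\mathbb Z^r$ such that $x\circ\varphi=2x$. We write $N:=\ker x$.

**Convention 2.2.** We fix a finite symmetric generating set $S$ of $\Gamma$ with $x(S)=\{-1,0,1\}^r$, and denote word length by $|\gamma|$. We give $\mathbb R^r$ the supremum norm and put $T_j:=\mathbb R^r/2^j\mathbb Z^r$.

For $j\ge2$ and $k\ge0$, consider the finite $\Gamma$-sets
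$$Q_{j,k}:=\Gamma/\varphi^k(\Gamma_j),\qquad\text{where }\ \Gamma_j:=x^{-1}(2^j\mathbb Z^r).$$
Each is a connected graph, with an edge from $q$ to $sq$ for every $s\in S$. The endomorphism $\varphi$ induces injections $\iota\colon Q_{j,k}\to Q_{j,k+1}$. If $\gamma_1,\dots,\gamma_m$ represent the cosets in $\Gamma/\varphi(\Gamma)$, then
$$\iota(\gamma q)=\varphi(\gamma)\,\iota(q)\qquad\text{and}\qquad Q_{j,k+1}=\coprod_{i=1}^m\gamma_i\,\iota(Q_{j,k}).\tag{2.1}$$

**Definition 2.3.** The *tower* $Y_j$ is the union of the graphs $Q_{j,0},\dots,Q_{j,j}$, with an additional *vertical* edge from $q$ to $\iota(q)$ for each $q\in Q_{j,k}$ with $k<j$. The vertices of $Q_{j,k}$ have *height* $k$. The graph $X_j$ is obtained by gluing two copies $Y_j^+$ and $Y_j^-$ of $Y_j$ along $Q_{j,j}$. We denote by $X$ the coarse disjoint union of the $X_j$.

A vertex of $X_j$ has at most $|S|+2$ neighbours, so $X$ has bounded geometry. The *ends* of $X_j$ are its two copies of $Q_{j,0}=\mathbb Z^r/2^j\mathbb Z^r$. Note that $N$ acts trivially on them.

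**Definition 2.4.** Triangulate the unit cubes of $T_j$ without adding vertices. The two ends then define simplicial maps $a_j^\pm\colon T_j\to P_1(X_j)$. Let $[T]$ be the $K$-homology class of the flat Dirac operator of $\coprod_jT_j$. We set
$$y:=a^+_*[T]-a^-_*[T]\ \in\ KX_r(X).$$

**Remark 2.5.** Define $h\colon Q_{j,k}\to T_j$ by $h(\gamma\,\varphi^k(\Gamma_j)):=2^{-k}x(\gamma)$. Since $h\circ\iota=h$, this gives a 1-Lipschitz map $X_j\to T_j$. When $2^j>4d$, it extends affinely over simplices to
$$h\colon P_d(X_j)\longrightarrow T_j,$$
and $h\circ a_j^\pm$ is the identity.

## 3. Sliding the Bott class

In this section, $(\Gamma,\varphi,x)$ is an expanding triple. We show that a class in $K_*(C^*\Gamma)$ which is fixed by the transfer can be moved along all the towers at once.

**Definition 3.1.** Let $\mathcal E$ be $C^*\Gamma$, viewed as a bimodule over itself, with the usual left action and with the right action given by $\varphi$. As a right module, it is free on $\gamma_1,\dots,\gamma_m$. So the left action is a $*$-homomorphism
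$$\Phi\colon C^*\Gamma\longrightarrow M_m(C^*\Gamma).$$
Explicitly, $\Phi(\gamma)_{il}=\gamma'$ if $\gamma\gamma_l=\gamma_i\varphi(\gamma')$, and the other entries are zero. We call the induced endomorphism $\Phi_*$ of $K_*(C^*\Gamma)$ the *transfer*.

If $\pi$ is a $*$-homomorphism and $f$ is a projection commuting with its image, we write $f\pi$ for the $*$-homomorphism $b\mapsto f\pi(b)$.

**Lemma 3.2** (Sliding Lemma). *Let $\pi\colon C^*\Gamma\to A$ be a unital $*$-homomorphism. Let $t\in A$ be a partial isometry such that*

(a) *$t\,\pi(\gamma)=\pi(\varphi(\gamma))\,t$ for all $\gamma\in\Gamma$;*

(b) *$t^*\pi(\gamma)\,t=0$ for all $\gamma\notin\varphi(\Gamma)$.*

*Then $f_0:=t^*t$ and $f_1:=\sum_i\pi(\gamma_i)\,tt^*\pi(\gamma_i)^*$ are projections commuting with the image of $\pi$, and*
$$(f_1\pi)_*=(f_0\pi)_*\circ\Phi_*.$$

*Proof.* By (a) and its adjoint, $t^*t$ commutes with $\pi(\Gamma)$. Put $t_i:=\pi(\gamma_i)t$. By (b), we have $t_i^*t_l=\delta_{il}f_0$. Hence the row $V:=(t_1,\dots,t_m)$ is a partial isometry from $\operatorname{diag}(f_0,\dots,f_0)$ to $f_1$. By (a), we have $\pi(\gamma)t_l=t_i\pi(\gamma')$ whenever $\gamma\gamma_l=\gamma_i\varphi(\gamma')$. This says that $\pi(\gamma)V=V\cdot M_m(\pi)(\Phi(\gamma))$. Therefore $f_1$ commutes with $\pi(\Gamma)$, and $V$ conjugates $M_m(f_0\pi)\circ\Phi$ into $f_1\pi$. ∎

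<p align="center">* * *</p>

Suppose now that $N$ has property (T). Its Kazhdan projection $p\in C^*N\subset C^*\Gamma$ acts in every unitary representation as the projection onto the $N$-invariant vectors. Since $N$ is normal, $p$ is central in $C^*\Gamma$, and $x$ induces an isomorphism $pC^*\Gamma\cong C^*\mathbb Z^r$. Its inverse is a non-unital $*$-homomorphism
$$\nu\colon C^*\mathbb Z^r\longrightarrow C^*\Gamma,$$
which is a section of the quotient map.

**Notation 3.3.** Let $\beta\in K_r(C^*\mathbb Z^r)$ be the Bott class, that is, the $r$-fold external power of the class $[u]\in K_1(C^*\mathbb Z)$ of the generator. We put $\tilde\beta:=\nu_*(\beta)\in K_r(C^*\Gamma)$.

**Proposition 3.4** (Invariance of the Bott class). *If $N$ has property* (T), *then $\Phi_*(\tilde\beta)=\tilde\beta$.*

*Proof.* Let $\mathcal F$ and $\Psi_*$ be the bimodule and the transfer associated with multiplication by $2$ on $\mathbb Z^r$. The map $\Phi_*\nu_*$ is induced by the bimodule $p\mathcal E\cong C^*\mathbb Z^r$. An element $\gamma\in\Gamma$ acts on the right of this bimodule through $x(\varphi(\gamma))=2x(\gamma)$. In particular, $N$ acts trivially, and
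$$p\mathcal E\cong\mathcal F\otimes_{C^*\mathbb Z^r}pC^*\Gamma .$$
Hence $\Phi_*\nu_*=\nu_*\Psi_*$, and it remains to see that $\Psi_*(\beta)=\beta$. For $r=1$, we have
$$\Psi(u)=\begin{pmatrix}0&u\\1&0\end{pmatrix},$$
whose class is $[u]$. In general, $\Psi$ is the $r$-th tensor power of this homomorphism. ∎

**Theorem 3.5** (Vanishing of the index). *If $N$ has property* (T), *then $\mu_{\max}(y)=0$.*

*Proof.* Let $A\subset C^*_{\max}(X)$ be the unital algebra generated by the bounded scalar matrices of finite propagation (Definition A.1). Each $\gamma\in\Gamma$ permutes $X$ and moves points by at most $|\gamma|$. This defines $\pi\colon C^*\Gamma\to A$.

Let $e^\pm$ be the characteristic function of the union, over all $j$, of the ends lying in $Y_j^\pm$. Let $e$ be that of the union of the middle levels $Q_{j,j}$. These projections commute with the image of $\pi$.

Let $t\in A$ send $\delta_q$ to $\delta_{\iota(q)}$ if $q\in Y_j^+$ has height less than $j$, and to zero otherwise. It has propagation one. By (2.1), it satisfies the hypotheses of the Sliding Lemma 3.2. Here $f_0$ is the characteristic function of the heights $0,\dots,j-1$ in the towers $Y^+_j$, and $f_1$ is that of the heights $1,\dots,j$. So we have an equality of orthogonal sums
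$$f_0+e=e^++f_1 .$$
By Lemma 3.2 and Proposition 3.4, we have $(f_1\pi)_*(\tilde\beta)=(f_0\pi)_*(\tilde\beta)$. Cancelling, and arguing likewise in the towers $Y_j^-$, we get
$$(e^+\pi)_*(\tilde\beta)=(e\pi)_*(\tilde\beta)=(e^-\pi)_*(\tilde\beta).\tag{3.1}$$

Since $N$ acts trivially on the ends, $e^\pm\pi$ factors through the translation representation $\rho^\pm$ of $C^*\mathbb Z^r$ on them. Thus (3.1) gives $\rho^+_*(\beta)=\rho^-_*(\beta)$. By Lemma A.3, these two classes are the indices of $a^+_*[T]$ and $a^-_*[T]$, up to a common sign. ∎

## 4. A twisted Kazhdan extension

For the triple $(\mathbb Z^r,2,\mathrm{id})$, the graph $X_j$ is a cylinder and Theorem 3.5 holds because $y=0$. We now construct a triple for which $y$ will be non-zero. Fix $r\ge3$.

**Definition 4.1.** Let $\omega$ be the standard symplectic form on $\mathbb Z^4$. Let $H$ be the set $\mathbb Z^r\times\mathbb Z^4\times\mathbb Z^4\times\mathbb Z$ with the product
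$$(x,v,b,c)\,(x',v',b',c'):=\big(x+x',\ v+v',\ b+b'+x_3v',\ c+c'+\omega(v,v')+x_1x_2'\big).$$
This is a central extension of $\mathbb Z^{r+4}$ defined by a bilinear cocycle. An element $g\in\mathrm{Sp}_4(\mathbb Z)$ acts on it by the automorphism $(x,v,b,c)\mapsto(x,gv,gb,c)$. We set
$$\Gamma:=H\rtimes\mathrm{Sp}_4(\mathbb Z).$$
Let $\varphi$ be the identity on $\mathrm{Sp}_4(\mathbb Z)$ and the dilation $(x,v,b,c)\mapsto(2x,2v,4b,4c)$ on $H$. Let $x\colon\Gamma\to\mathbb Z^r$ be the first coordinate.

Clearly, $(\Gamma,\varphi,x)$ is an expanding triple and $\Gamma$ is finitely presented. We keep this triple for the rest of the paper.

**Lemma 4.2.** *The group $N$ has property* (T).

*Proof.* The group $\mathbb Z^4\rtimes\mathrm{Sp}_4(\mathbb Z)$ has property (T), being a lattice in the Kazhdan group $\mathbb R^4\rtimes\mathrm{Sp}_4(\mathbb R)$; see [4, §§1.5 and 1.7]. The quotient of $N$ by the central coordinate $c$ is $(\mathbb Z^4\oplus\mathbb Z^4)\rtimes\mathrm{Sp}_4(\mathbb Z)$. As a set, it is the product of two subgroups isomorphic to $\mathbb Z^4\rtimes\mathrm{Sp}_4(\mathbb Z)$, so it has property (T) as well. The element $(0,0,0,2)$ is a commutator in $N$, so $N$ has finite abelianization. Finally, by a theorem of Serre, a central extension of a Kazhdan group is Kazhdan if its abelianization is finite [4, §1.7]. ∎

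**Notation 4.3.** Let $E=\mathbb R^{r+9}$ be the Lie group defined by the same formula as $H$. The group $\Gamma$ acts on $E$ by $(n,g)\cdot z:=n\,g(z)$. In coordinates, this action is *affine, with integer coefficients*. The projection $E\to\mathbb R^r$ is equivariant, where $\gamma$ acts on $\mathbb R^r$ as the translation by $x(\gamma)$. We write $\mathrm{vol}:=dx_1\wedge\dots\wedge dx_r$, on $\mathbb R^r$, on $T_j$ and on $E$.

**Lemma 4.4** (Invariant primitive). *On $E$, the form $\mathrm{vol}$ is the differential of a $\Gamma$-invariant form.*

*Proof.* Consider the 1-forms
$$\theta:=db-x_3\,dv\qquad\text{and}\qquad\alpha:=dc-\omega(v,dv)-x_1\,dx_2,$$
the first one being $\mathbb R^4$-valued. The forms $dx_i$, $dv$, $\theta$ and $\alpha$ are invariant under left translations. An element $g\in\mathrm{Sp}_4(\mathbb Z)$ fixes $dx_i$ and $\alpha$, and multiplies $dv$ and $\theta$ by $g$. Hence the 2-forms
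$$\Omega:=\sum_{i,l}\omega_{il}\,dv_i\wedge dv_l\qquad\text{and}\qquad\kappa:=\sum_{i,l}\omega_{il}\,dv_i\wedge\theta_l$$
are $\Gamma$-invariant. We have $d\alpha=-\Omega-dx_1\wedge dx_2$. Since $d\theta=-dx_3\wedge dv$, we also have $d\kappa=-\Omega\wedge dx_3$. Therefore
$$d(\kappa-\alpha\wedge dx_3)=dx_1\wedge dx_2\wedge dx_3 .$$
It remains to multiply by $dx_4\wedge\dots\wedge dx_r$. ∎

## 5. Separating the two ends

Lemma 4.4 shows that the top class of $\mathbb Z^r$ vanishes in the real cohomology of $\Gamma$. We need the same vanishing on the Rips complex of a high level $Q_{j,k}$. This is not automatic, because short elements of $\Gamma$ have fixed points in $Q_{j,k}$, and the Rips complex collapses the corresponding loops. The next lemma will show that these collapses are harmless.

**Lemma 5.1** (Short stabilizers). *For every $L$, there is $k(L)$ with the following property. If $k\ge k(L)$ and $q\in Q_{j,k}$, then the elements of $\Gamma$ of length at most $L$ which fix $q$ have a common fixed point in $E$.*

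*Proof.* Let $F$ be a set of elements of length at most $L$ with no common fixed point in $E$. Its fixed-point equations form an inconsistent linear system with integer coefficients. So some integral combination of them reads $0=n_F$, with $n_F\ne0$. There are only finitely many sets $F$. Choose $k(L)$ such that $2^{k(L)}$ divides none of the $n_F$. For $k\ge k(L)$, no such $F$ has a common fixed point in $(\mathbb Z/2^k)^{r+9}$.

On the other hand, $\varphi^k(\Gamma)$ fixes the origin modulo $2^k$. So there is an equivariant map $Q_{j,k}\to(\mathbb Z/2^k)^{r+9}$, and no such $F$ fixes a point of $Q_{j,k}$. ∎

**Proposition 5.2** (Vanishing on high levels). *Give $Q_{j,k}$ its own graph metric. If $k\ge k(3d)$ and $2^j>4d$, then $h^*[\mathrm{vol}]=0$ in $H^r(P_d(Q_{j,k});\mathbb R)$.*

*Proof.* Write $P:=P_d(Q_{j,k})$. By a *resolution*, we mean a rule $F$ which assigns to each simplex $\sigma$ of $P$ a non-negatively graded cochain complex $F(\sigma)$, with functorial restrictions to faces, and with compatible quasi-isomorphisms $\mathbb R\to F(\sigma)$. The double complex
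$$\prod_{\sigma_0\subsetneq\dots\subsetneq\sigma_n}F^{\,l}(\sigma_0)$$
then computes the real cohomology of the barycentric subdivision of $P$, naturally in $F$. So a compatible family of cocycles in the $F(\sigma)$ defines a class in $H^*(P;\mathbb R)$. This class is preserved by morphisms of resolutions, and it vanishes if the family has a compatible primitive. For the resolution $F_{\rm dR}$ by differential forms on the geometric simplices, we recover the usual de Rham class.

Let $M$ be either $E$ or $\mathbb R^r$. Define $F_M(\sigma)$ to be the complex of families $(\xi_q)_{q\in\sigma}$ of differential forms on $M$ such that
$$\gamma^*\xi_{\gamma q}=\xi_q\qquad\text{whenever }\ |\gamma|\le d\ \text{ and }\ q,\gamma q\in\sigma .$$

*Claim 1: $F_M$ is a resolution.*

Fix $q\in\sigma$. For each $q'\in\sigma$, choose $\gamma_{q'}$ of length at most $d$ with $\gamma_{q'}q=q'$, taking $\gamma_q=1$. Evaluation at $q$ identifies $F_M(\sigma)$ with the complex of forms on $M$ invariant under all the elements
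$$\gamma_{q''}^{-1}\,\gamma\,\gamma_{q'}\qquad(q',q''\in\sigma,\ \ |\gamma|\le d,\ \ \gamma q'=q'').$$
These elements fix $q$ and have length at most $3d$. By Lemma 5.1, they have a common fixed point in $M$. Being affine, they commute with the radial contraction onto that point. Hence the Poincaré Lemma holds for the invariant forms, which proves the claim.

*Claim 2: The constant family $\mathrm{vol}$ in $F_{\mathbb R^r}$ represents a non-zero multiple of $h^*[\mathrm{vol}]$.*

For $q\in\sigma$, let $\ell_q\colon|\sigma|\to\mathbb R^r$ be the affine map with $\ell_q(\gamma q)=-x(\gamma)$ whenever $|\gamma|\le d$ and $\gamma q\in\sigma$. An element of length at most $3d$ fixing $q$ has a fixed point in $\mathbb R^r$, so it lies in $N$. It follows that $\ell_q$ is well defined, and that $\ell_{\gamma q}=\gamma\circ\ell_q$ for $\gamma$ as above. Consequently, for a family $(\xi_q)$ in $F_{\mathbb R^r}(\sigma)$, the form $\ell_q^*\xi_q$ does not depend on $q$. This defines a morphism of resolutions $F_{\mathbb R^r}\to F_{\rm dR}$. On $|\sigma|$, we have $h=h(q)-2^{-k}\ell_q$. So this morphism sends the constant family $\mathrm{vol}$ to $(-2^k)^r\,h^*\mathrm{vol}$, as claimed.

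Finally, the projection $E\to\mathbb R^r$ induces a morphism of resolutions $F_{\mathbb R^r}\to F_E$. In $F_E$, the constant family $\mathrm{vol}$ has a compatible primitive, by Lemma 4.4. Hence its class is zero. ∎

**Theorem 5.3** (Separation of the ends). *Let $d\ge1$. For all sufficiently large $j$, the cycles $a_j^+(T_j)$ and $a_j^-(T_j)$ have different classes in $H_r(P_d(X_j);\mathbb R)$.*

*Proof.* Let $C:=\max_{s\in S}|\varphi(s)|$ and $d':=d\,C^{3d}$. Choose $k_0\ge\max(d,k(3d'))$ and put $k_1:=k_0+2d$. Let $j>k_1$ satisfy $2^j>4d'$.

Let $U$ be the full subcomplex of $P_d(X_j)$ on the vertices of $Y_j^+$ of height at most $k_0+d$. Let $U'$ be the full subcomplex on the vertices of $Y_j^-$ together with the vertices of $Y_j^+$ of height at least $k_0$. Then $P_d(X_j)=U\cup U'$.

Send each vertex $q$ of $U\cap U'$, of height $k$ say, to $\iota^{k_1-k}(q)\in Q_{j,k_1}$. A path of length at most $d$ between two such vertices stays in $Y_j^+$, between the heights $k_0-d$ and $k_1$. When we push this path up to height $k_1$, its vertical edges collapse, and each other edge becomes a path of length at most $C^{3d}$. We thus obtain a simplicial map
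$$U\cap U'\longrightarrow P_{d'}(Q_{j,k_1}),$$
which commutes with $h$. By Proposition 5.2, the class $h^*[\mathrm{vol}]$ vanishes on $U\cap U'$.

By Mayer–Vietoris, some class in $H^r(P_d(X_j);\mathbb R)$ restricts to $h^*[\mathrm{vol}]$ on $U$ and to zero on $U'$. It is non-zero on $a_j^+(T_j)\subset U$, by Remark 2.5, and it is zero on $a_j^-(T_j)\subset U'$. ∎

*Proof of Theorem 1.1.* By Lemma 4.2 and Theorem 3.5, we have $\mu_{\max}(y)=0$. Suppose that $ny=0$ for some integer $n\neq0$. Then this relation already holds in $K_r(P_d(X))$ for some $d$. For large $j$, the finite complex $P_d(X_j)$ is a connected component of $P_d(X)$. Project to this component and take the degree $r$ part of the Chern character. We find that the two tori have the same class in $H_r(P_d(X_j);\mathbb R)$ for all large $j$. This contradicts Theorem 5.3. ∎

## 6. Two consequences

We first give a consequence whose statement involves no $C^*$-algebra. It compares two of Gromov's measures of size for a closed oriented Riemannian manifold $M$. The *rational filling radius* is the infimum of those $R$ for which $M$ bounds rationally in its $R$-neighbourhood in $L^\infty(M)$ [10]. The *$K$-area* is the supremum of the inverse curvature norms of the Hermitian bundles with connection on $M$ having a non-zero Chern number [11].

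**Theorem 6.1** ($K$-area versus filling radius). *There are closed connected spin Riemannian 4-manifolds $M_j$, of uniformly bounded geometry, whose rational filling radii tend to infinity and whose $K$-areas are bounded.*

*Proof.* Take $r=4$. Start with $(T_j^+\amalg T_j^-)\times[0,1]$, where $T_j^\pm$ are two copies of $T_j$. Identify the ends of $X_j$ with the lattice points of $T_j^\pm\times\{1\}$. Add a 5-dimensional 0-handle for every other vertex. Add a 1-handle for every edge $(q,s)$ and for every vertical edge, so that the two tori receive opposite orientations. Then attach 2-handles along the following loops:

- the relators of a fixed finite presentation of $\Gamma$ on $S$, read from every vertex;
- the loops expressing $\iota(sq)=\varphi(s)\iota(q)$, for fixed words representing the $\varphi(s)$;
- for $q$ in an end, the loop formed by the edge $(q,s)$ and the straight segment from $q$ to $q+x(s)$.

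We choose the framings so that the spin structure extends. The loops have bounded length, and boundedly many of them pass through any given handle or unit cube. So finitely many local models suffice, and the resulting bordisms $W_j$ carry metrics of uniformly bounded geometry, flat on the tori. Let $M_j$ be the new boundary component. In $W_j$, it is homologous to $T_j^+-T_j^-$.

For some fixed $d$, the maps $a^\pm_j$ extend to uniformly Lipschitz maps $W_j\to P_d(X_j)$. Suppose that $M_j$ has a rational filling within distance $R$. Subdivide it finely, and send each of its vertices to a nearest point of $M_j$ and then to a nearby vertex of $X_j$. This makes the two tori homologous in $P_{d'}(X_j)$, with $d'$ depending only on $R$. By Theorem 5.3, the filling radii tend to infinity.

Suppose now that there are bundles $B_n$ on $M_{j_n}$ whose curvatures tend to zero, with $\langle\mathrm{ch}_2(B_n),[M_{j_n}]\rangle\ne0$. The bordism $W_j$ is built on $M_j$ by attaching handles of index $3$, $4$ and $5$. Their attaching regions are simply connected and of bounded size. On such a region, a bundle with curvature at most $\varepsilon$ has a trivialization with connection form $O(\varepsilon)$, uniformly in the rank. Cutting off this form extends the bundle over the handle, with curvature $O(\varepsilon)$. After three such rounds, $B_n$ is defined on $W_{j_n}$, and its curvature still tends to zero.

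Let $\mathcal H_n$ be the sum of the fibres of $B_n$ over the vertices of $X_{j_n}$, and put
$$A:=\prod_n\operatorname{End}(\mathcal H_n)\Big/\bigoplus_n\operatorname{End}(\mathcal H_n).$$
Parallel transport along the edges defines unitaries $\pi(s)\in A$, and a partial isometry $t\in A$ for each of the two towers. The first family of 2-handles shows that $\pi$ is a representation of $\Gamma$. The second gives hypothesis (a) of the Sliding Lemma, and hypothesis (b) follows from (2.1). So the proof of (3.1) applies in $A$.

By the third family, $e^\pm\pi$ factors through $\mathbb Z^4$. It is the asymptotic holonomy of the direct image of $B_n|_{T^\pm_{j_n}}$ on the unit torus $\mathbb R^4/\mathbb Z^4$. By the index formula for almost flat bundles [6, 7], the rank map $K_0(A)\to\prod\mathbb Z/\bigoplus\mathbb Z$ sends $(e^\pm\pi)_*(\tilde\beta)$ to the sequence $\langle\mathrm{ch}_2(B_n),[T_{j_n}^\pm]\rangle$, up to a universal sign. By (3.1), these two numbers agree for large $n$. Hence $\langle\mathrm{ch}_2(B_n),[M_{j_n}]\rangle=0$, a contradiction.

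So there is $\varepsilon>0$, independent of $j$, such that $\mathrm{ch}_2$ vanishes for all bundles on $M_j$ with curvature less than $\varepsilon$. If $B$ has curvature less than $\varepsilon/2$, apply this to $B$ and to $B\otimes B$. It follows that both Chern numbers $c_1^2$ and $c_2$ of $B$ vanish. ∎

<p align="center">* * *</p>

We end by returning to groups.

**Corollary 6.2.** *If the space $X$ of Theorem 1.1 embeds coarsely into a countable group $G$, then the maximal Baum–Connes assembly map of $G$, with suitable coefficients, is not rationally injective. In particular, $X$ does not embed coarsely into any direct limit of a sequence of hyperbolic groups, the connecting homomorphisms being arbitrary.*

*Proof.* Let $D\subset\ell^\infty(G,\mathcal K)$ be the closure of the functions supported within bounded distance of the image of $X$. Willett and Yu identify the assembly map of $G$ with coefficients in $D$ with the coarse assembly map of $X$, for the reduced and for the maximal completions [21, 22]. This gives the first assertion.

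A hyperbolic group embeds coarsely into Hilbert space, so its reduced assembly map is injective for all coefficients [20]. The same then holds for its maximal assembly map. Both sides of the latter commute with direct limits of groups along arbitrary homomorphisms [3]. So injectivity passes to the limit. ∎

**Remark 6.3.** Thus, either some sequence of finite graphs of bounded degree embeds coarsely into no countable group, or the maximal assembly map with coefficients fails to be injective for some group. We do not know which of the two alternatives our space $X$ realizes.

## Appendix A. Recollection on maximal Roe algebras

We refer to [9] and [18] for the following material. A discrete metric space has *bounded geometry* if, for each $R$, its balls of radius $R$ have bounded cardinality. A *coarse disjoint union* of finite connected graphs is their disjoint union, with a metric which restricts to the graph metrics and for which the distance from the $j$-th graph to all the others tends to infinity.

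**Definition A.1.** Let $X$ have bounded geometry, and let $\mathcal K$ denote the compact operators on a separable Hilbert space. The algebraic Roe algebra $\mathbb C[X]$ consists of the $X\times X$ matrices with uniformly bounded entries in $\mathcal K$ which have *finite propagation*, that is, which vanish outside a bounded neighbourhood of the diagonal. The *maximal Roe algebra* $C^*_{\max}(X)$ is its enveloping $C^*$-algebra. We view bounded scalar matrices of finite propagation inside it by tensoring with a fixed rank-one projection.

**Remark A.2.** The $K$-homology of $P_d(X)$ is the locally finite one. The map $\mu_{\max}$ is natural for coarse maps. For a spin manifold of bounded geometry coarsely equivalent to $X$, it sends the class of the Dirac operator $D$ to its index. This index is determined by the homomorphism $g\mapsto g(D)$, on functions $g\in C_0(\mathbb R)$ with compactly supported Fourier transform.

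The last statement is a special case of the comparison of assembly maps in [18].

**Lemma A.3.** *Let $Z$ be the coarse disjoint union of the $\mathbb Z^r/2^j\mathbb Z^r$, and let $\rho\colon C^*\mathbb Z^r\to C^*_{\max}(Z)$ be given by translations. Then $\mu_{\max}[T]=\pm\rho_*(\beta)$, with a sign depending only on $r$.*

*Proof.* Cut $\mathbb R^r$ and the tori $T_j$ into unit cubes. The $\mathbb Z^r$-invariant, locally compact operators of finite propagation on the spinors of $\mathbb R^r$ then form the algebra $\mathbb C[\mathbb Z^r]\otimes\mathcal K$. Letting them act on $2^j\mathbb Z^r$-periodic spinors, for all $j$, is the homomorphism $\rho\otimes\mathrm{id}$. By finite propagation speed, it sends $g(D_{\mathbb R^r})$ to the family of the $g(D_{T_j})$, whenever $g$ has compactly supported Fourier transform. So it sends the equivariant index of $D_{\mathbb R^r}$ to $\mu_{\max}[T]$. That equivariant index is $\pm[u]$ for $r=1$, hence $\pm\beta$ in general by multiplicativity. ∎

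## References

[1] P. Balmer and M. Matthey, Codescent theory I: Foundations, *Topology Appl.* **145** (2004).

[2] P. Balmer and M. Matthey, Model theoretic reformulation of the Baum–Connes and Farrell–Jones conjectures, *Adv. Math.* **189** (2004).

[3] A. Bartels, S. Echterhoff and W. Lück, Inheritance of isomorphism conjectures under colimits, in *K-theory and noncommutative geometry*, Eur. Math. Soc., 2008.

[4] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's property (T)*, Cambridge University Press, 2008.

[5] X. Chen, Q. Wang and G. Yu, The maximal coarse Baum–Connes conjecture for spaces which admit a fibred coarse embedding into Hilbert space, *Adv. Math.* **249** (2013).

[6] A. Connes, M. Gromov and H. Moscovici, Conjecture de Novikov et fibrés presque plats, *C. R. Acad. Sci. Paris* **310** (1990).

[7] M. Dadarlat, Group quasi-representations and index theory, *J. Topol. Anal.* **4** (2012).

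[8] A. Dranishnikov, S. Ferry and S. Weinberger, Large Riemannian manifolds which are flexible, *Ann. of Math.* **157** (2003).

[9] G. Gong, Q. Wang and G. Yu, Geometrization of the strong Novikov conjecture for residually finite groups, *J. Reine Angew. Math.* **621** (2008).

[10] M. Gromov, Filling Riemannian manifolds, *J. Differential Geom.* **18** (1983).

[11] M. Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in *Functional analysis on the eve of the 21st century II*, Birkhäuser, 1996.

[12] B. Hanke and T. Schick, The strong Novikov conjecture for low degree cohomology, *Geom. Dedicata* **135** (2008).

[13] N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum–Connes conjecture, *Geom. Funct. Anal.* **12** (2002).

[14] G. Margulis, Explicit constructions of expanders, *Problemy Peredachi Informatsii* **9** (1973).

[15] V. Nekrashevych, $C^*$-algebras and self-similar groups, *J. Reine Angew. Math.* **630** (2009).

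[16] OpenAI, A torsion-free counterexample to reduced Baum–Connes injectivity, *Preprint*, 2026.

[17] OpenAI, An irrational-trace counterexample to reduced Baum–Connes, *Preprint*, 2026.

[18] H. Oyono-Oyono and G. Yu, $K$-theory for the maximal Roe algebra of certain expanders, *J. Funct. Anal.* **257** (2009).

[19] M. Pimsner, A class of $C^*$-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$, in *Free probability theory*, Fields Inst. Commun. 12, 1997.

[20] G. Skandalis, J.-L. Tu and G. Yu, The coarse Baum–Connes conjecture and groupoids, *Topology* **41** (2002).

[21] R. Willett and G. Yu, Higher index theory for certain expanders and Gromov monster groups I, *Adv. Math.* **229** (2012).

[22] R. Willett and G. Yu, Higher index theory for certain expanders and Gromov monster groups II, *Adv. Math.* **229** (2012).

[23] G. Yu, The Novikov conjecture for groups with finite asymptotic dimension, *Ann. of Math.* **147** (1998).

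[24] G. Yu, The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space, *Invent. Math.* **139** (2000).
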